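\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\bp}{\mathbf p}
\newcommand{\one}{\mathbf 1}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[Inhomogeneous critical percolation in high dimensions]{Inhomogeneous critical percolation in high dimensions:\\ The inverse-square borderline and a non-uniqueness phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

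\begin{document}

\begin{abstract}
Consider independent bond percolation on $\Z^d$ in which the edge $e$ is open with a probability $p_e\geq p_c$ that tends to $p_c$ at infinity. Chayes, Chayes and Durrett (1987) studied how slowly $p_e-p_c$ must decay for an infinite cluster to exist, and identified the borderline power law in the plane. We solve this problem in high dimensions: the borderline is $p_e-p_c\asymp|e|^{-2}$, and at this rate of decay there is a non-trivial phase transition in the constant prefactor $\kappa$. We also prove that the borderline model has a phase with \emph{infinitely many} infinite clusters. In natural units, there is no infinite cluster when $\kappa<2(d-4)$, and there are infinitely many when
\[
\frac{2(d-4)}{1-\nabla}<\kappa<\frac{(d-2)^2}{4},
\]
where $\nabla<1$ is an open triangle diagram. This interval is non-empty for the nearest-neighbour lattice in all sufficiently large dimensions, and for sufficiently spread-out lattices in every dimension $d>6$.
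\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Give $\Z^d$ the edges $\{x,x+v\}$ with $v\in\Lambda_0$, where $\Lambda_0$ is either the set of unit vectors (the \emph{nearest-neighbour lattice}) or the set $\{v:0<\|v\|_\infty\leq L\}$ (the \emph{spread-out lattice}). Given numbers $\bp=(p_e)$ indexed by the edges, let $\P_\bp$ be the law of the random subgraph in which each edge $e$ is \emph{open} with probability $p_e$, independently of the others. Its connected components are called \emph{clusters}, and we write $x\lr y$ if $x$ and $y$ lie in the same cluster. When $p_e$ is a constant $p$, there is a critical value $p_c$ below which all clusters are finite and above which an infinite cluster exists. By the theorem of Aizenman, Kesten and Newman \cite{AKN}, reproved by Burton and Keane \cite{BuK}, there is never more than one.

\medskip

Chayes, Chayes and Durrett \cite{CCD} proposed to study the birth of the infinite cluster by letting $p_e$ decrease to $p_c$ as the distance $|e|$ from the midpoint of $e$ to the origin grows. The problem is to find the rate of decay at which an infinite cluster first appears. For $p_e-p_c\approx|e|^{-\lambda}$ in two dimensions, they proved that the borderline is $\lambda=1/\nu$, assuming the existence of the correlation length exponent $\nu$. This is the rate at which the local correlation length at $e$ is comparable to $|e|$, so the same answer is natural in every dimension. Their theorem is two-dimensional, however, and to our knowledge the borderline has not been determined for any $d\geq3$. Much of the later work on inhomogeneous percolation concerns defects supported on a subspace; see \cite{NW} for the high-dimensional case and \cite{LMSV} for a uniqueness theorem in that setting.

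\medskip

One may also ask how many infinite clusters there are. In the plane the answer is at most one, since already at $p_c$ the origin is surrounded by infinitely many open circuits. In higher dimensions there is no such constraint, and the proofs of \cite{AKN,BuK} are unavailable because the measure is not translation invariant. Phases with infinitely many infinite clusters are nevertheless usually associated with nonamenable graphs \cite{GN,BS}. The closest earlier example to ours is due to Benjamini and Kozma \cite{BeK}. They glued copies of a high-dimensional lattice into a tree to build a graph $G$ of subexponential growth for which $G\times\Z$ has infinitely many infinite clusters at criticality.

\medskip

In this paper we determine the borderline in high dimensions, where $\nu=1/2$ \cite{Hara90}. We also show that a phase with infinitely many infinite clusters occurs on $\Z^d$ itself, for edge probabilities that are radially decreasing and everywhere above $p_c$.

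\begin{defn}\label{def:main}
Let $\tau(x)=\P_{p_c}(0\lr x)$, and let $g(x)=\frac14\pi^{-d/2}\Gamma(\frac d2-1)|x|^{2-d}$ be the Green function of $-\Delta$ on $\R^d$. We call the lattice \textbf{high-dimensional} if $d>6$ and there is a constant $b>0$ such that
\begin{equation}\label{eq:H}
\tau(x)\sim b\,g(x)\qquad\text{as }x\to\infty.
\end{equation}
A \textbf{profile} is a family $\bp=(p_e)$ with $p_c\leq p_e<1$ for every $e$. It has \textbf{amplitude} $\kappa\in[0,\infty)$ if
\[
p_e=p_c+\frac{1-p_c}{b\,|\Lambda_0|}\cdot\frac{\kappa+o(1)}{|e|^2}\qquad\text{as }|e|\to\infty .
\]
It \textbf{percolates} if there is an infinite cluster $\P_\bp$-almost surely. By Kolmogorov's zero-one law, a profile that does not percolate has only finite clusters almost surely. Finally, for a finite non-empty set $\Lambda\subseteq\Z^d\setminus\{0\}$ we define the \textbf{open triangle}
\[
\nabla(\Lambda)=\frac1{|\Lambda|}\sum_{v\in\Lambda}(\tau*\tau*\tau)(v),\qquad\text{and put}\qquad\nabla=\nabla(\Lambda_0).
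\]
\end{defn}

We take two facts from the lace expansion literature.
\begin{enumerate}
\item[(A)] The asymptotic formula \eqref{eq:H} holds for the nearest-neighbour lattice with $d\geq11$ \cite{Hara08,FvdH}, and for the spread-out lattice with $d>6$ and $L$ sufficiently large \cite{HHS}.
\item[(B)] For the nearest-neighbour lattice, $\nabla=O(1/d)$ as $d\to\infty$; see \cite{HS} and \cite[Proposition 1.3]{Hara08}. For the spread-out lattice with $d>6$ fixed, $\nabla\to0$ as $L\to\infty$. The latter follows from the bound $\tau(x)\leq C_dL^{-1}|x|^{2-d}$ for $x\neq0$ and large $L$, proved in a stronger form in \cite{HHS}.
\end{enumerate}

Our first theorem solves the problem of Chayes, Chayes and Durrett for all the lattices in (A).

\begin{thm}\label{thm:threshold}
For every high-dimensional lattice there exists $\kappa_c$ with $2(d-4)\leq\kappa_c<\infty$ such that a profile of amplitude $\kappa$ percolates if $\kappa>\kappa_c$ and does not percolate if $\kappa<\kappa_c$.
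\end{thm}

\begin{cor}\label{cor:exponent}
Let $c,\lambda>0$, and let $\bp$ be a profile on a high-dimensional lattice with $p_e=p_c+c|e|^{-\lambda}$ for all but finitely many $e$. Then $\bp$ percolates if $\lambda<2$ and does not percolate if $\lambda>2$.
\end{cor}

The second theorem concerns the number of infinite clusters. It also shows that the lower bound on $\kappa_c$ is sharp in the limit of small $\nabla$.

\begin{thm}\label{thm:nonunique}
Consider a high-dimensional lattice.
\begin{enumerate}
\item[\emph{(i)}] Every percolating profile of amplitude $\kappa<(d-2)^2/4$ has infinitely many infinite clusters almost surely.
\item[\emph{(ii)}] If $\nabla<(d-6)^2/(d-2)^2$ then
\[
2(d-4)\leq\kappa_c\leq\frac{2(d-4)}{1-\nabla}<\frac{(d-2)^2}{4}.
\]
\end{enumerate}
In particular, there is a non-empty open interval of amplitudes with infinitely many infinite clusters for the nearest-neighbour lattice with $d$ sufficiently large, and for the spread-out lattice with $d>6$ and $L$ sufficiently large.
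\end{thm}

The number $(d-2)^2/4$ is the optimal constant in Hardy's inequality. Our proofs also show that, within the non-uniqueness phase, the amplitude changes the exponent of the two-point function. For $0\leq\kappa<(d-2)^2/4$, let $\alpha(\kappa)$ be the smaller root of $\alpha(d-2-\alpha)=\kappa$.

\begin{thm}\label{thm:exponent}
Let $\bp$ be a profile of amplitude $\kappa<(d-2)^2/4$ on a high-dimensional lattice, and suppose that $(1-\nabla)\kappa>2(d-4)$. Then
\[
|x|^{2-d+\alpha((1-\nabla)\kappa)-o(1)}\leq\P_\bp(0\lr x)\leq|x|^{2-d+\alpha(\kappa)+o(1)}\qquad\text{as }x\to\infty .
\]
\end{thm}

Exponents that vary with the amplitude are familiar from the physics of marginal perturbations; see the survey \cite{IPT}.

\begin{rk}
The two constants have a heuristic explanation. In mean-field theory, the probability $u(x)$ that $x$ lies in an infinite cluster solves $\Delta u+\kappa|x|^{-2}u=u^2$, up to normalization. The scale-invariant solution $(\kappa-2(d-4))|x|^{-2}$ is positive exactly when $\kappa>2(d-4)$, whereas the linear operator $-\Delta-\kappa|x|^{-2}$ stays positive up to the Hardy constant. This is the distinction between global and local survival for superprocesses \cite{EP}. The difference between the two constants is $(d-6)^2/4$, which vanishes at the upper critical dimension.
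\end{rk}

\begin{rk}
We do not determine $\kappa_c$ exactly, and we do not prove that the infinite cluster becomes unique for large $\kappa$. These questions are discussed in Section~\ref{sec:closing}.
\end{rk}

\subsection{About the proofs and organization}

We regard the model as critical percolation together with a sparse independent set of extra edges, which we call \emph{shortcuts}.

\medskip

\noindent\textbf{Section 2: Upper bounds on connection probabilities.}
The BK inequality bounds the two-point function by the Green function of a discrete analogue of $-\Delta-\kappa|x|^{-2}$. Below the Hardy constant we control this Green function by using powers of $|x|$ as supersolutions.

\medskip

\noindent\textbf{Section 3: Finiteness and non-uniqueness of clusters.}
When $\kappa<2(d-4)$, the exploration of a cluster has bounded relative entropy with respect to the exploration of a critical cluster, and therefore terminates. Below the Hardy constant, we find a measure on $\Z^d$ that gives finite mass to each cluster but, if there is percolation, infinite mass to the union of the infinite clusters.

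\medskip

\noindent\textbf{Section 4: Lower bounds on connection probabilities.}
This is the main step. Inclusion-exclusion reverses the BK bound up to an error term. The difficulty is that this term involves the perturbed two-point function, for which we have no regularity theory, and whose upper and lower bounds have different exponents. We sum the inequality against an explicit test function, so that the error acts on the test function instead. Its only effect is then to replace $\kappa$ by $(1-\nabla)\kappa$.

\medskip

\noindent\textbf{Section 5: Existence of infinite clusters.}
The mismatch of exponents prevents a direct second moment argument. We show instead that a weighted flux out of every finite set is bounded below, and conclude with the differential inequality of Duminil-Copin and Tassion \cite{DCT}. When $\nabla$ is not small, we first use long shortcuts and then exchange them for lattice edges.

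\section{Upper bounds on connection probabilities}\label{sec:upper}

Fix a high-dimensional lattice. We write
\[
\jb x=\max\{|x|,1\},\qquad w_s(x)=\jb x^{-s},\qquad h=\frac{d-2}2,\qquad F(s)=s(d-2-s).
\]
Thus $h>2$, the function $F$ is symmetric about $h$ with maximum $h^2$, and $F(2)=2(d-4)$. By \eqref{eq:H} we have $\tau\asymp w_{d-2}$. In particular, all critical clusters are finite almost surely, since uniqueness \cite{AKN} and Harris' inequality give $\tau(x)\geq\P_{p_c}(0\lr\infty)^2$.

It will be convenient to work with a slightly more general model.

\begin{defn}
Let $\Lambda$ be a finite symmetric set with $\Lambda_0\subseteq\Lambda\subseteq\Z^d\setminus\{0\}$. Add to the lattice a new edge, called a \textbf{shortcut}, between each pair of vertices whose difference lies in $\Lambda$. (It may be parallel to a lattice edge.) In a \textbf{shortcut model of amplitude $\kappa$}, all edges are independent, each lattice edge is open with probability $p_c$, and the shortcut between $u$ and $v$ is open with probability $q(u,v)=q(v,u)\in[0,1)$, where
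\begin{equation}\label{eq:q}
\lim_{x\to\infty}|x|^2q(x,x+v)=\frac{\kappa}{b|\Lambda|}\qquad\text{for every }v\in\Lambda .
\end{equation}
We set $q(u,v)=0$ if $u-v\notin\Lambda$. We write $\P$ for the law of the model and $\sigma(x,y)=\P(x\lr y)$, where connections may use edges of both kinds.
\end{defn}

A profile $\bp$ of amplitude $\kappa$ has the same clusters, in law, as the shortcut model of amplitude $\kappa$ with $\Lambda=\Lambda_0$ and $q(e)=(p_e-p_c)/(1-p_c)$.

We treat $\tau(x,y)=\tau(x-y)$, $q$ and $\sigma$ as symmetric non-negative matrices, acting on functions from either side, and we put
\[
T=\tau q\qquad\text{and}\qquad M=\tau q\sigma .
\]
Inequalities between matrices are entrywise. The constants implicit in $\lesssim$ may depend on the model and on the exponents in use, but not on vertices, radii or sets. We use the Harris and BK inequalities freely (see \cite{vdBK,Grimmett}), as well as the tree-graph inequality of Aizenman and Newman \cite{AN}, which states that in any independent bond percolation
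\begin{equation}\label{eq:tree}
\P(x\lr y,\ x\lr z)\leq\sum_a\P(x\lr a)\,\P(a\lr y)\,\P(a\lr z).
\end{equation}

Cutting an open self-avoiding path at its first shortcut, or at all of its shortcuts, and applying the BK inequality gives
\begin{equation}\label{eq:dyson}
\sigma\leq\tau+T\sigma\qquad\text{and}\qquad\sigma\leq\sum_{n\geq0}T^n\tau .
\end{equation}
To make use of these bounds we need to know how $\tau$ acts on powers.

\begin{lem}\label{lem:powers}
Let $0<s<d-2$, and let $f:\Z^d\to[0,\infty)$ satisfy $|x|^{s+2}f(x)\to c\in[0,\infty)$ as $x\to\infty$. Then $|x|^s(\tau f)(x)\to bc/F(s)$. In particular, $\tau w_{s+2}\asymp w_s$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:powers}]
Let $0<\delta<1/2$ and $r=|x|\geq1/\delta$. In the sum $\sum_u\tau(x-u)f(u)$, the terms with $|u|\leq\delta r$, with $|u-x|\leq\delta r$, or with $|u|\geq r/\delta$ contribute at most a constant times $(\delta^{d-2-s}+\delta^2+\delta^s)r^{-s}$. By \eqref{eq:H}, the remaining terms form a Riemann sum. Letting $r\to\infty$ and then $\delta\to0$ shows that
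\[
(\tau f)(x)=bc\int_{\R^d}g(x-u)|u|^{-s-2}\,\mathrm du+o(|x|^{-s}).
\]
The integral is radial and homogeneous of degree $-s$, and its Laplacian is $-|x|^{-s-2}$. Since $\Delta|x|^{-s}=-F(s)|x|^{-s-2}$, it equals $|x|^{-s}/F(s)$.
\end{proof}

Applying the lemma twice gives
\begin{equation}\label{eq:triangle}
\tau*\tau*\tau\lesssim w_{d-6}.
\end{equation}

The series in \eqref{eq:dyson} could diverge because of the values of $q$ near the origin. To \textbf{trim} a shortcut model means to set $q$ equal to zero on finitely many shortcuts. This preserves the amplitude. It also preserves the probabilities of having no infinite cluster and of having infinitely many, since these are tail events. When $\Lambda=\Lambda_0$, trimming changes finitely many of the numbers $p_e$ within $(0,1)$, and so changes connection probabilities by at most a constant factor.

For $0<s<d-2$, call a shortcut model \textbf{$s$-contractive} if $Tw_s\leq\rho w_s$ for some $\rho<1$. Further trimming preserves this property.

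\begin{prop}\label{prop:weighted}
Let $0<s<d-2$. A shortcut model of amplitude $\kappa<F(s)$ can be made $s$-contractive by trimming. Every $s$-contractive model satisfies
\begin{equation}\label{eq:weighted}
\sigma w_{s+2}\lesssim w_s,\qquad\text{and hence}\qquad\sigma(x,y)\lesssim\jb x^{-s}\jb y^{s+2}.
\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:weighted}]
By \eqref{eq:q} we have $|x|^{s+2}(qw_s)(x)\to\kappa/b$, so Lemma~\ref{lem:powers} gives $|x|^s(Tw_s)(x)\to\kappa/F(s)$. Fix $\rho\in(\kappa/F(s),1)$. Then $Tw_s\leq\rho w_s$ outside a finite set. Now trim all shortcuts with an endpoint in the ball of radius $r$. This decreases $Tw_s$, and makes it tend to zero pointwise as $r\to\infty$ by dominated convergence. The inequality therefore holds everywhere once $r$ is large.

In an $s$-contractive model, \eqref{eq:dyson} and Lemma~\ref{lem:powers} give $\sigma w_{s+2}\lesssim\sum_nT^nw_s\leq(1-\rho)^{-1}w_s$. The pointwise bound follows by keeping a single term of the sum $(\sigma w_{s+2})(x)$.
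\end{proof}

In Section~\ref{sec:lower} we will also need bounds that are accurate near the diagonal.

\begin{prop}\label{prop:pointwise}
In an $h$-contractive shortcut model of amplitude $\kappa$,
\begin{equation}\label{eq:Mbound}
M(x,y)\lesssim\jb y^{-2}\jb{x-y}^{4-d}\,\one\bigl(|x-y|\leq|y|/2\bigr)+\jb x^{-h}\jb y^{-h}.
\end{equation}
Moreover, for each fixed $n\in\Z^d$,
\begin{equation}\label{eq:Mlimit}
\limsup_{y\to\infty}|y|^2M(y+n,y)\leq\frac\kappa{b|\Lambda|}\sum_{v\in\Lambda}(\tau*\tau)(n-v).
\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:pointwise}]
Fix $y$; all constants below are independent of it. Define
\[
k(x)=\jb x^{-h}\jb y^{-h}\qquad\text{and}\qquad f_t(x)=\jb y^{t+2-d}\jb{x-y}^{-t}\,\one\bigl(|x-y|\leq|y|/2\bigr).
\]
If $|x-y|>|y|/2$ then $\jb{x-y}\gtrsim\max\{\jb x,\jb y\}$, so $\tau(\cdot,y)\lesssim f_{d-2}+k$. By assumption $Tk\leq\rho k$. We claim that
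\begin{equation}\label{eq:Tf}
Tf_t\lesssim f_{t-2}+k\qquad\text{for }t\in\{d-2,d-4\}.
\end{equation}
Indeed, with $\ell=\max_{v\in\Lambda}|v|$ we have
\[
(qf_t)(u)\lesssim\jb y^{t-d}\jb{u-y}^{-t}\,\one\bigl(|u-y|\leq|y|/2+\ell\bigr).
\]
Since $2<t<d$, Lemma~\ref{lem:powers} gives $(Tf_t)(x)\lesssim\jb y^{t-d}\jb{x-y}^{2-t}$. If $|x-y|\leq|y|/2$, the right side is $f_{t-2}(x)$. If $|x-y|>|y|/2$ and $|x|\leq4(\jb y+\ell)$, it is $\lesssim\jb y^{2-d}\lesssim k(x)$. If $|x|>4(\jb y+\ell)$, we use instead that $qf_t$ has bounded total mass and is supported in $\{|u|\leq|x|/2\}$, which gives $(Tf_t)(x)\lesssim|x|^{2-d}\leq k(x)$. This proves \eqref{eq:Tf}.

Distinguishing whether or not $\jb{x-y}\leq\delta\jb y$ shows that $f_{d-6}\leq\delta^2f_{d-4}+C_\delta k$ for every $\delta>0$. Taking $\delta$ small in \eqref{eq:Tf} gives $Tf_{d-4}\leq\frac12f_{d-4}+Ck$. Hence, for a sufficiently large constant $K$, the function $f=f_{d-4}+Kk$ satisfies $Tf\leq\rho'f$ for some $\rho'<1$. Also $T\tau(\cdot,y)\lesssim f$ by \eqref{eq:Tf}. It follows from \eqref{eq:dyson} that
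\[
M(\cdot,y)\leq\sum_{j\geq1}T^j\tau(\cdot,y)\lesssim f,
\]
which is \eqref{eq:Mbound}.

In the same way, the terms with $j\geq2$ sum to at most a constant times $Tf\lesssim f_{d-6}+k$, and this is $O(|y|^{-4})$ at the point $y+n$. For the term $j=1$ we have
\[
|y|^2(\tau q\tau)(y+n,y)=\sum_{v\in\Lambda}\sum_{u\in\Z^d}\tau(n-v-u)\,|y|^2q(y+u+v,y+u)\,\tau(u).
\]
Since $q\leq1$, the terms with $|u|>|y|/2$ contribute $O(|y|^{6-d})=o(1)$. In the remaining terms $|y|^2q$ is bounded. As $\tau$ is square-summable, \eqref{eq:Mlimit} follows from \eqref{eq:q} by dominated convergence.
\end{proof}

\section{Finiteness and non-uniqueness of clusters}\label{sec:number}

In this section we draw two conclusions from Proposition~\ref{prop:weighted}, using the exponents $s=2$ and $s>h$ respectively. The first rests on a relative entropy bound for exploration processes, of the kind used by Dewan and Muirhead \cite{DM}.

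\begin{prop}\label{prop:finite}
No profile of amplitude $\kappa<2(d-4)$ percolates.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
Since $\kappa<F(2)$, we may assume after trimming that the associated shortcut model is $2$-contractive. Then \eqref{eq:weighted} gives
\begin{equation}\label{eq:four}
\sum_x\P_\bp(0\lr x)\jb x^{-4}<\infty .
\end{equation}
Fix an ordering of the lattice edges. Explore the cluster of the origin by repeatedly revealing the first unrevealed edge that touches the part of the cluster found so far, stopping if there is none. Let $H_n$ be the relative entropy of the law of the first $n$ steps under $\P_\bp$ with respect to their law under $\P_{p_c}$. The relative entropy of a Bernoulli$(p_e)$ variable with respect to a Bernoulli$(p_c)$ variable is at most $(p_e-p_c)^2/(p_c(1-p_c))$. Hence, by the chain rule,
\[
H_n\leq H:=\sum_e\frac{(p_e-p_c)^2}{p_c(1-p_c)}\,\P_\bp(0\text{ is connected to an endpoint of }e),
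\]
and $H<\infty$ by \eqref{eq:four}. Let $E_n$ be the event that at least $n$ edges are revealed. Applying the data processing inequality to $\one_{E_n}$ gives
\[
\P_\bp(E_n)\log\frac1{\P_{p_c}(E_n)}\leq H+\log2 .
\]
Critical clusters are finite, so $\P_{p_c}(E_n)\to0$, and therefore $\P_\bp(E_n)\to0$. Thus the cluster of the origin is finite almost surely. By Harris' inequality the same holds for every vertex.
\end{proof}

The second conclusion is analogous to the fact that boundedness of the two-point matrix on $\ell^2$ rules out uniqueness on a transitive graph; see \cite{Hutch}. Without transitivity we have no uniform lower bound on $\theta(x):=\P(x\lr\infty)$, and we obtain a substitute by counting shortcuts.

\begin{prop}\label{prop:many}
If a shortcut model of amplitude $\kappa<h^2$ has an infinite cluster with positive probability, then it has infinitely many almost surely.
\end{prop}

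\begin{proof}[Proof of Proposition~\ref{prop:many}]
Choose $s\in(h,d-2)$ with $F(s)>\kappa$, and trim the model so that it is $s$-contractive. Give each vertex $x$ the mass $m(x)=\jb x^{-s-2}$. The expected mass of the cluster of $x$ is $(\sigma m)(x)$, which is finite by \eqref{eq:weighted}. So almost surely every cluster has finite mass, and it suffices to show that the union of the infinite clusters has infinite mass almost surely.

We have $\theta(0)>0$ by Harris' inequality. Since critical clusters are finite, every infinite open self-avoiding path uses infinitely many shortcuts. Thus, on the event $0\lr\infty$, there are almost surely infinitely many pairs $(u,v)$ for which the events $\{0\lr u\}$, $\{$the shortcut $uv$ is open$\}$ and $\{v\lr\infty\}$ occur disjointly. By the Borel--Cantelli lemma, the BK inequality and \eqref{eq:weighted},
\[
\infty=\sum_{u,v}\sigma(0,u)q(u,v)\theta(v)\lesssim\sum_vm(v)\theta(v).
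\]
Hence the variables $X_n=\sum_{|x|\leq n}m(x)\one(x\lr\infty)$ satisfy $\E X_n\to\infty$.

On the other hand, the BK inequality gives $\P(x\lr\infty,\,y\lr\infty)\leq\sigma(x,y)+\theta(x)\theta(y)$. Therefore
\[
\operatorname{Var}X_n\leq\sum_xm(x)(\sigma m)(x)\lesssim\sum_x\jb x^{-2s-2},
\]
and the last sum is finite because $s>h$. By Chebyshev's inequality, the increasing sequence $X_n$ tends to infinity almost surely.
\end{proof}

\section{Lower bounds on connection probabilities}\label{sec:lower}

Throughout this section we fix an $h$-contractive shortcut model of amplitude $\kappa$, and an exponent $\gamma$ such that
\begin{equation}\label{eq:gamma}
2<\gamma<h\qquad\text{and}\qquad F(\gamma)<(1-\nabla(\Lambda))\kappa .
\end{equation}
Our aim is the following estimate. Its first term gives the lower bound in Theorem~\ref{thm:exponent}. Its second term compares connections from the origin with connections from other vertices, and will be used to construct infinite clusters.

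\begin{prop}\label{prop:key}
For every $y\in\Z^d$,
\[
\jb y^{\gamma+2-d}+\sum_x\jb x^{\gamma-d}\sigma(x,y)\lesssim\sigma(0,y).
\]
\end{prop}

We begin by reversing the first inequality in \eqref{eq:dyson}. The inclusion-exclusion argument goes back to Aizenman and Newman \cite{AN}; compare also the reversed Simon--Lieb inequality of Duminil-Copin and Panis \cite{DCP}. Define the matrix $B$ by
\[
B(a,z)=\tau(a,z)M(a,z)+\tfrac12M(a,z)^2 .
\]

\begin{lem}[Reversing the BK bound]\label{lem:reverse}
We have $\sigma+\tau B\sigma\geq\tau+\tau q\sigma$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:reverse}]
Fix $x$ and $y$. Let $C$ be the set of vertices joined to $x$ by open lattice edges alone. This is a critical cluster, so it is finite, and $\sigma(x,y)=\tau(x,y)+\P(x\lr y,\ y\notin C)$.

For a finite set $D$, let $\sigma^D(v,y)$ be the probability that $v$ and $y$ are joined by an open path with no vertex in $D$. This is zero if $v$ or $y$ lies in $D$. By the BK inequality,
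\begin{equation}\label{eq:off}
\sigma^D(v,y)\geq\sigma(v,y)-\sum_{z\in D}\sigma(v,z)\sigma(z,y).
\end{equation}
For $u\in D$ and $v\in u+\Lambda$, let $E_{uv}$ be the event that the shortcut $uv$ is open and $v$ is joined to $y$ by an open path with no vertex in $D$. These events are jointly independent of $\{C=D\}$, and on $\{C=D\}$ each of them implies that $x\lr y$ and $y\notin C$. We have $\P(E_{uv})=q(u,v)\sigma^D(v,y)$. If $(u,v)\neq(u',v')$ and $v,v'\notin D$ then the two shortcuts are distinct, so \eqref{eq:tree} gives
\[
\P(E_{uv}\cap E_{u'v'})\leq q(u,v)q(u',v')\sum_z\sigma(v,z)\sigma(v',z)\sigma(z,y).
\]
The same bound holds trivially if $v$ or $v'$ lies in $D$. We apply Bonferroni's inequality to the events $E_{uv}$, use \eqref{eq:off}, and average over $C$. The result is
\begin{align*}
\P(x\lr y,\ y\notin C)&\geq\sum_{u,v}\P(u\in C)\,q(u,v)\sigma(v,y)\\
&\quad-\sum_{u,v,z}\P(u,z\in C)\,q(u,v)\sigma(v,z)\sigma(z,y)\\
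&\quad-\frac12\sum_{u,u',z}\P(u,u'\in C)\,(q\sigma)(u,z)\,(q\sigma)(u',z)\,\sigma(z,y).
\end{align*}
The first sum is $(\tau q\sigma)(x,y)$, which is finite by \eqref{eq:Mbound}. By \eqref{eq:tree} for critical percolation, $\P(u,u'\in C)\leq\sum_a\tau(x,a)\tau(a,u)\tau(a,u')$. The second and third sums are therefore at most
\[
\sum_{a,z}\tau(x,a)\,\tau(a,z)M(a,z)\,\sigma(z,y)\qquad\text{and}\qquad\sum_{a,z}\tau(x,a)\,M(a,z)^2\,\sigma(z,y)
\]
respectively. The lemma follows.
\end{proof}

We next show that, when applied to a suitable power of $|x|$, the matrix $B$ is asymptotically at most $\nabla(\Lambda)$ times $q$.

\begin{lem}[The error is a triangle]\label{lem:error}
Let $2<s<d-4$, and let $\varphi:\Z^d\to[0,\infty)$ satisfy $|x|^s\varphi(x)\to c<\infty$. Then $\varphi B\lesssim w_{s+2}$ and
\[
\limsup_{z\to\infty}|z|^{s+2}(\varphi B)(z)\leq\frac{c\kappa}b\,\nabla(\Lambda).
\]
\end{lem}

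\begin{proof}[Proof of Lemma~\ref{lem:error}]
The first term on the right of \eqref{eq:Mbound} is at most a constant times $\tau(x,y)$. Hence
\begin{multline*}
B(a,z)\lesssim\jb z^{-2}\jb{a-z}^{6-2d}\,\one\bigl(|a-z|\leq|z|/2\bigr)\\+\tau(a,z)\jb a^{-h}\jb z^{-h}+\jb a^{2-d}\jb z^{2-d}.
\end{multline*}
We multiply by $\varphi(a)\lesssim\jb a^{-s}$ and sum over $a$.

Since $h>2$, the second term contributes $\lesssim\jb z^{-h}(\tau w_{s+2})(z)\lesssim\jb z^{-h-s}$. Since $s>2$, the third term contributes $\lesssim\jb z^{2-d}$. Both contributions are $o(|z|^{-s-2})$, the latter because $s<d-4$.

Since $d>6$, the first term contributes $\lesssim\jb z^{-s-2}$. This proves that $\varphi B\lesssim w_{s+2}$. Moreover, for $r\geq1$, the part of this contribution coming from $|a-z|>r$ is $\lesssim r^{6-d}\jb z^{-s-2}$.

For the finitely many terms $a=z+n$ with $|n|\leq r$ we use \eqref{eq:Mlimit}, which also shows that $M(z+n,z)^2=O(|z|^{-4})$. Altogether,
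\[
\limsup_{z\to\infty}|z|^{s+2}(\varphi B)(z)\leq\frac{c\kappa}{b|\Lambda|}\sum_{v\in\Lambda}\sum_{|n|\leq r}\tau(n)(\tau*\tau)(n-v)+Cr^{6-d}.
\]
Letting $r\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Let $s=d-2-\gamma$, so that $h<s<d-4$ and $F(s)=F(\gamma)$. Define
\[
\zeta=w_{s+2}=w_{d-\gamma}\qquad\text{and}\qquad\varphi=\zeta\tau .
\]
By Lemma~\ref{lem:powers} we have $\varphi\asymp w_s$ and $|x|^s\varphi(x)\to b/F(\gamma)$. Hence $(\varphi q)(z)/\zeta(z)\to\kappa/F(\gamma)$ by \eqref{eq:q}. Together with Lemma~\ref{lem:error} and \eqref{eq:gamma}, this gives
\[
\liminf_{z\to\infty}\frac{(\varphi q)(z)-(\varphi B)(z)}{\zeta(z)}\geq\frac{(1-\nabla(\Lambda))\kappa}{F(\gamma)}>1 .
\]
So there exist $\eta>0$, a finite set $U$ and a constant $C$ such that
\begin{equation}\label{eq:sub}
\varphi q-\varphi B-\zeta\geq\eta\zeta-C\one_U .
\end{equation}

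Multiplying the inequality of Lemma~\ref{lem:reverse} on the left by $\zeta$ gives
\[
(\zeta\sigma)(y)+(\varphi B\sigma)(y)\geq\varphi(y)+(\varphi q\sigma)(y).
\]
All four terms are finite. Indeed, $\varphi q$ and $\varphi B$ are bounded by constant multiples of $\zeta$, and \eqref{eq:weighted} gives $(\zeta\sigma)(y)\lesssim\jb y^{h+2}\sum_x\jb x^{-s-2-h}$, which converges because $s>h$. We may therefore rearrange and apply \eqref{eq:sub} to obtain
\[
\varphi(y)+\eta\,(\zeta\sigma)(y)\leq C\sum_{z\in U}\sigma(z,y).
\]
By Harris' inequality $\sigma(z,y)\leq\sigma(0,y)/\sigma(0,z)$. Since $U$ is finite, the proposition follows.
\end{proof}

\section{Existence of infinite clusters}\label{sec:existence}

In this section we prove the following proposition and deduce the main theorems.

\begin{prop}\label{prop:existence}
Let $\Lambda$ be a finite symmetric set with $\Lambda_0\subseteq\Lambda\subseteq\Z^d\setminus\{0\}$, and suppose that $0<\kappa<h^2$ satisfies $(1-\nabla(\Lambda))\kappa>2(d-4)$. Then for every $t>0$ there is a shortcut model with this set $\Lambda$ and amplitude $\kappa+t$ in which $\P(0\lr\infty)>0$.
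\end{prop}

\subsection{A lower bound on the flux}

We write $0\lr_Su$ if $0$ and $u$ are joined by an open path all of whose vertices lie in $S$.

\begin{lem}\label{lem:flux}
In the setting of Section~\ref{sec:lower} there exists $c>0$ such that, for every finite set $S$ containing the origin,
\[
\sum_{u\in S}\ \sum_{v\in(u+\Lambda)\setminus S}\P(0\lr_Su)\,\jb v^{-2}\geq c .
\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:flux}]
For an integer $R\geq1$, let $A=\{y:R\leq|y|\leq2R\}$ and $\psi=\sigma\one_A$. Summing Proposition~\ref{prop:key} over $y\in A$ gives
\begin{equation}\label{eq:average}
R^{\gamma+2}+\sum_y\jb y^{\gamma-d}\psi(y)\lesssim\psi(0).
\end{equation}
We first upgrade this to the pointwise bound
\begin{equation}\label{eq:decay}
\psi(x)\lesssim\jb x^{-\gamma}\psi(0),
\end{equation}
uniformly in $R$. Let $m=\sup_x\jb x^\gamma\psi(x)$, which is finite by \eqref{eq:weighted} because $\gamma<h$. By \eqref{eq:dyson} we have $\psi\leq\tau\one_A+T\psi$. For the first term, Lemma~\ref{lem:powers} and \eqref{eq:average} give
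\[
\tau\one_A\lesssim R^{\gamma+2}\,\tau w_{\gamma+2}\lesssim\psi(0)\,w_\gamma .
\]
For the second, note that $T(x,y)\lesssim\jb{x-y}^{2-d}\jb y^{-2}$, and let $0<\delta<1/2$. The vertices $y$ with $\jb{x-y}\leq\delta\jb x$ contribute at most $C\delta^2m\jb x^{-\gamma}$ to $(T\psi)(x)$, where $C$ does not depend on $\delta$. For all other $y$ we have $\jb{x-y}\geq\frac\delta2\max\{\jb x,\jb y\}$, and so $T(x,y)\leq C_\delta\jb x^{-\gamma}\jb y^{\gamma-d}$. By \eqref{eq:average}, these vertices contribute at most $C_\delta'\jb x^{-\gamma}\psi(0)$. Thus $m\leq C\delta^2m+C_\delta''\psi(0)$, and choosing $\delta$ small proves \eqref{eq:decay}.

Now let $S$ be given, and take $R$ so large that $A\cap S=\emptyset$. Cutting an open self-avoiding path from $0$ to a vertex of $A$ at its first exit from $S$, and applying the BK inequality, gives
\[
\psi(0)\leq\sum_{u\in S}\ \sum_{v\in(u+\Lambda)\setminus S}\P(0\lr_Su)\,\psi(v).
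\]
Here we used that $\Lambda_0\subseteq\Lambda$. The lemma follows from \eqref{eq:decay}, since $\gamma>2$ and $0<\psi(0)<\infty$.
\end{proof}

The passage from this bound to percolation is the argument of Duminil-Copin and Tassion \cite{DCT}, with sprinkling at an inverse-square rate.

\begin{proof}[Proof of Proposition~\ref{prop:existence}]
Take any shortcut model with the set $\Lambda$ and amplitude $\kappa$, and trim it so that it is $h$-contractive. Since $F(2)<(1-\nabla(\Lambda))\kappa$, there is an exponent $\gamma$ satisfying \eqref{eq:gamma}, and so Lemma~\ref{lem:flux} applies. For $u-v\in\Lambda$ and $t\geq0$ define
\[
r(u,v)=\frac1{b|\Lambda|\jb u\jb v}\qquad\text{and}\qquad1-q_t(u,v)=(1-q(u,v))\,e^{-t\,r(u,v)}.
\]
The shortcut model $\P_t$ with probabilities $q_t$ has amplitude $\kappa+t$ and dominates $\P_0=\P$.

Let $V_n=\{x:|x|\leq n\}$ and $\theta_n(t)=\P_t(0\lr V_n^c)$. Let $\mathcal S$ be the set of vertices of $V_n$ that are not connected to $V_n^c$. Suppose that $\mathcal S=S$ and $0\in S$. Then a shortcut $uv$ with $u\in S$ and $v\notin S$ is closed, and it is pivotal for $\{0\lr V_n^c\}$ whenever $0\lr_Su$. The event $\{\mathcal S=S\}$ does not depend on the edges with both endpoints in $S$, so it is independent of $\{0\lr_Su\}$. Russo's formula and Lemma~\ref{lem:flux} therefore give
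\begin{align*}
\theta_n'(t)&=\sum_{\text{shortcuts }uv}r(u,v)\,\P_t(uv\text{ is closed and pivotal})\\
&\geq\sum_{S\ni0}\P_t(\mathcal S=S)\sum_{u\in S}\ \sum_{v\in(u+\Lambda)\setminus S}r(u,v)\,\P_t(0\lr_Su)\geq c'(1-\theta_n(t)),
\end{align*}
where $c'>0$ does not depend on $n$ or $t$. Hence $\theta_n(t)\geq1-e^{-c't}$ for every $n$, and we let $n\to\infty$.
\end{proof}

\subsection{Exchanging shortcuts for lattice edges}

To prove that $\kappa_c$ is finite without assuming that $\nabla$ is small, we use a comparison of pivotal probabilities in the manner of Aizenman and Grimmett \cite{AG}.

\begin{lem}\label{lem:exchange}
If $\P(0\lr\infty)>0$ in some shortcut model, then some profile of finite amplitude percolates.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:exchange}]
For each shortcut $e$, choose a shortest lattice path $\pi_e$ between its endpoints, and let $\ell$ be the maximal length of these paths. For shortcuts $e$ and lattice edges $f$ put
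\[
r(e)=-\log(1-q(e))\qquad\text{and}\qquad r'(f)=p_c^{-\ell}\sum_{e:\,f\in\pi_e}r(e).
\]
Then $r'(f)\lesssim|f|^{-2}$ for $|f|\geq1$. For $0\leq t\leq1$, let $\mathbb Q_t$ be the product measure under which each shortcut $e$ is closed with probability $\exp(-(1-t)r(e))$ and each lattice edge $f$ is closed with probability $(1-p_c)\exp(-t\,r'(f))$.

Let $\mathcal A=\{0\lr V_n^c\}$, and let $I_t(e)$ be the $\mathbb Q_t$-probability that the edge $e$ is closed and pivotal for $\mathcal A$. Suppose that a shortcut $e$ is closed and pivotal, and open the edges $f_1,f_2,\ldots$ of $\pi_e$ one at a time. The event $\mathcal A$ fails at the start and holds at the end. So for some $i$, the edge $f_i$ is closed and pivotal once $f_1,\ldots,f_{i-1}$ have been opened. For each fixed $i$, the law of the configuration with $f_1,\ldots,f_{i-1}$ opened has density at most $p_c^{-\ell}$ with respect to $\mathbb Q_t$. Thus $I_t(e)\leq p_c^{-\ell}\sum_{f\in\pi_e}I_t(f)$, and Russo's formula gives
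\[
\frac{\mathrm d}{\mathrm dt}\mathbb Q_t(\mathcal A)=\sum_fr'(f)I_t(f)-\sum_er(e)I_t(e)\geq0 .
\]
Letting $n\to\infty$ yields $\mathbb Q_1(0\lr\infty)\geq\mathbb Q_0(0\lr\infty)>0$. Under $\mathbb Q_1$ all shortcuts are closed, and the lattice edges follow a profile with $p_f-p_c\leq r'(f)$. This profile is bounded above by one of finite amplitude.
\end{proof}

\subsection{Completing the proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:threshold} and Corollary~\ref{cor:exponent}]
Let $\kappa_c$ be the infimum of the amplitudes of percolating profiles. If $\kappa'>\kappa$, then any profile of amplitude $\kappa'$ dominates any profile of amplitude $\kappa$ outside a finite set. The existence of an infinite cluster is an increasing tail event, so every profile of amplitude greater than $\kappa_c$ percolates. Proposition~\ref{prop:finite} gives $\kappa_c\geq2(d-4)$.

Since $h^2-2(d-4)=(d-6)^2/4>0$, we can fix $\kappa$ with $2(d-4)<\kappa<h^2$. Let $\Lambda=\{v:0<\|v\|_\infty\leq\ell\}$. By \eqref{eq:triangle} we have $\nabla(\Lambda)\to0$ as $\ell\to\infty$, so Proposition~\ref{prop:existence} applies when $\ell$ is large. Lemma~\ref{lem:exchange} then shows that $\kappa_c<\infty$.

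The profile in Corollary~\ref{cor:exponent} has amplitude $0$ if $\lambda>2$. If $\lambda<2$, it dominates a profile of amplitude $\kappa_c+1$ outside a finite set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonunique}]
Part (i) is Proposition~\ref{prop:many} with $\Lambda=\Lambda_0$. The hypothesis of part (ii) is equivalent to $(1-\nabla)h^2>2(d-4)$. Proposition~\ref{prop:existence} with $\Lambda=\Lambda_0$ then gives $\kappa_c\leq\kappa+t$ for every $t>0$ and every $\kappa$ strictly between $2(d-4)/(1-\nabla)$ and $h^2$. This proves (ii). The final assertion follows from facts (A) and (B).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exponent}]
Take $\Lambda=\Lambda_0$, and recall that trimming changes connection probabilities by at most a constant factor. If $h<s<d-2-\alpha(\kappa)$ then $F(s)>\kappa$, and Proposition~\ref{prop:weighted} gives $\P_\bp(0\lr x)\lesssim\jb x^{-s}$. If $2<\gamma<\alpha((1-\nabla)\kappa)$ then \eqref{eq:gamma} holds, and Proposition~\ref{prop:key} gives $\P_\bp(0\lr x)\gtrsim\jb x^{\gamma+2-d}$. Both ranges are non-empty. Letting $s$ and $\gamma$ tend to their upper limits proves the theorem.
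\end{proof}

\section{Closing remarks}\label{sec:closing}

\noindent\textbf{A version with constant edge probabilities.}
The inhomogeneity can be moved from the measure to the graph. Take a shortcut model with $\Lambda=\Lambda_0$ that has infinitely many infinite clusters, trimmed so that $q\leq p_c$. Double each lattice edge $e$ independently with probability $q(e)/p_c$. Bernoulli-$p_c$ percolation on the resulting multigraph, averaged over the doubling, is the shortcut model. By Fubini's theorem, whenever Theorem~\ref{thm:nonunique}(ii) applies there is a deterministic set of edges of density zero whose doubling produces infinitely many infinite clusters at $p_c$ almost surely.

\medskip

\noindent\textbf{Large amplitudes.}
Above the Hardy constant we have proved only that an infinite cluster exists. We conjecture that every high-dimensional lattice has a second threshold $\kappa_u<\infty$, with infinitely many infinite clusters for $\kappa_c<\kappa<\kappa_u$ and exactly one for $\kappa>\kappa_u$. The number of infinite clusters would then pass through the values $0$, $\infty$ and $1$, as it does on the product of a tree with a line \cite{GN}.

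\medskip

\noindent\textbf{Exact thresholds.}
Our upper bounds treat the effective amplitude as $\kappa$, and our lower bounds treat it as $(1-\nabla)\kappa$. We expect the truth to be $a\kappa$, where $a\in(0,1)$ is a lattice-dependent constant expressing the local repulsion between the two critical clusters at the ends of a shortcut. This leads to the conjecture that
\[
\frac{\kappa_u}{\kappa_c}=\frac{(d-2)^2}{8(d-4)}
\]
for every high-dimensional lattice. In particular, the non-uniqueness phase should exist without any assumption on $\nabla$.

\end{document}
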